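\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cP}{\mathcal P}
\newcommand{\fI}{\mathfrak I}\newcommand{\fq}{\mathfrak q}
\newcommand{\sU}{\mathsf U}\newcommand{\sI}{\mathsf I}\newcommand{\sO}{\mathsf O}
\newcommand{\rG}{\mathrm G}\newcommand{\rK}{\mathrm K}
\newcommand{\tld}{\widetilde}\newcommand{\ovl}{\overline}
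\newcommand{\rhobar}{\overline\rho}\newcommand{\dg}{\mathrm d_{\mathrm{gph}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\JH}{JH}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fl}{Fl}

\title[Breuil's lattice conjecture in dimension three]{Breuil's lattice conjecture in dimension three:\\ ramified fields and arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The completed cohomology of a definite unitary group in three variables cuts out a lattice in a tame type at a place above $p$. For generic types, we show that this lattice is determined by the Galois representation at that place. The place may be ramified, the residual representation may be wildly ramified there, and the level and weight at all other places are arbitrary. The main step is a freeness theorem for patched modules. We prove it by carrying a duality pairing from one type to the next, using volume forms on potentially crystalline deformation spaces.
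\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hecke eigenspaces in completed cohomology should realize a $p$-adic local Langlands correspondence. Up to a multiplicity, they should therefore depend only on a local Galois representation. Breuil's lattice conjecture tests this on a finite-dimensional subspace, where the only unknown is the integral structure. We prove the conjecture for generic tame types of $\GL_3(K)$, without assuming that $K/\Q_p$ is unramified or that the level is minimal.

\subsection{Breuil's lattice conjecture}\label{intro:lattice}

Let $F/F^+$ be a CM extension with $F^+\neq\Q$, split at all places above $p$. Let $G_{/F^+}$ be a definite unitary group in three variables which splits over $F$. Fix a place $\wp\mid p$ of $F^+$ and a place of $F$ above it, with completion $K$, so that $G(F^+_\wp)\cong\GL_3(K)$. Let $e$ be the ramification index of $K/\Q_p$, and let $\cO$ be the ring of integers of a large finite extension of $\Q_p$.

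Let $U^\wp\subset G(\mathbb A_{F^+}^{\infty,\wp})$ be a compact open subgroup. Let $W$ be a $U^\wp$-stable $\cO$-lattice in an algebraic representation of the product of the groups $G(F^+_{\wp'})$ with $\wp'\mid p$ and $\wp'\ne\wp$. The completed cohomology is the limit of spaces of algebraic automorphic forms
\[
\tld H=\varprojlim_n\varinjlim_{U_\wp}S(U^\wp U_\wp,W/p^n).
\]
Let $r:G_F\to\GL_3(\cO)$ be attached to an automorphic representation of $G$. Write $\lambda$ for its system of Hecke eigenvalues, and put $\rho=r|_{G_K}$.

If $\rho$ is potentially crystalline of inertial type $\tau$, inertial local Langlands gives a representation $\sigma(\tau)$ of $\GL_3(\cO_K)$. The \emph{$\sigma(\tau)$-isotypic part} of $\tld H[\lambda]$ is its intersection with the $\sigma(\tau)$-isotypic subspace of $\tld H[\lambda][1/p]$.

\begin{thm}\label{main}
Assume that $\ovl r(G_{F(\zeta_p)})$ is adequate. Assume that $\rho$ is potentially crystalline, with Hodge--Tate weights $(2,1,0)$ at every embedding and with a $(7e+6)$-generic tame type $\tau$. Then, for all $U^\wp$ and $W$, the $\sigma(\tau)$-isotypic part of $\tld H[\lambda]$ is a direct sum of copies of a lattice $\sigma(\tau)^0_\rho\subset\sigma(\tau)$ which depends only on $\rho$.
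\end{thm}

The lattice is given in Definition \ref{def:lattice}. If several places above $p$ are treated together, one obtains the tensor product of the local lattices (Corollary \ref{cor:several}).

Breuil stated his conjecture for $\GL_2$ in \cite{Br}. Emerton, Gee and Savitt proved it for $K$ unramified and $\rhobar$ generic \cite{EGS}, and Chan extended their result to higher weights \cite{Chan}. For $\GL_3$, the first case is due to Le \cite{Le}. The closest results to ours are those of Le, Le Hung, Levin and Morra. In \cite[Theorem 1.1]{LLLM2} they treat $13$-generic types, assuming that $p$ is unramified in $F^+$, that $\ovl r$ is semisimple above $p$, and that the level is minimal. In \cite{Wild} they remove the semisimplicity. Both papers also require $F/F^+$ to be unramified and $r$ to be minimally ramified, at split places only.

Theorem \ref{main} removes all of these ramification and level hypotheses, and it imposes no condition on $r$ at the other places above $p$. For $e=1$ its genericity bound is the bound $13$ of \cite{LLLM2}. The proof also works under the genericity hypothesis of \cite{Wild}; see Remark \ref{rmk:gen}.

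One would like the same statement for $\GL_n$ and for all types and weights, and we do not prove this. Our genericity hypothesis forces $p\ge21(e+1)$. We also use that $\sigma(\tau)$ is residually multiplicity free, which fails for $n\geq4$ and in higher weight.

\subsection{Freeness of patched modules}

Let $R^\tau$ be the framed potentially crystalline deformation ring of $\rhobar$ of weights $(2,1,0)$ and type $\tau$. Taylor--Wiles patching attaches to each lattice $L\subset\sigma(\tau)$ a module $M(L)$ over a power series ring $\cR^\tau$ over $R^\tau$. As in \cite[\S5.2]{LLLM2}, the lattice conjecture follows once one of these modules is known to be locally free.

\begin{thm}[Theorem \ref{thm:free}]
Let $\tau$ be $(7e+6)$-generic. Let $L\subset\sigma(\tau)$ be a lattice whose cosocle is a Serre weight lying in the upper alcove at every embedding. Then $M(L)$ is projective over the normalization of $\cR^\tau$.
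\end{thm}

The corresponding results of \cite{LLLM2,Wild} glue cyclic modules. They use full presentations of the rings $R^\tau$ and the smoothness of the components of their special fibres. Neither is available to us when $K$ is ramified.

Instead we pair $M(L)$ with the dual of another patched module, with values in the dualizing module of $\cR^\tau$. After division by a suitable volume form, this pairing is perfect in codimension one. For two adjacent types, the two pairings agree up to a unit on any common component of the special fibres. Freeness therefore passes from a type to its neighbour. Finally, every type can be joined to one whose deformation ring is regular, and there the argument of Diamond and Fujiwara \cite{Dia} applies.

The idea of combining duality with divisor classes to identify patched modules is due to Manning \cite{Man}. Our argument uses no global self-duality, and it works in any rank. Chains of types starting at extremal weights are used to propagate modularity in \cite{LLLM2,Wild,OBW}. For $\GL_2$, freeness at non-minimal level is proved in \cite[\S8]{BHHMS}.

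\subsection{Results on deformation rings}

The local work is the construction of the volume forms. Theorem \ref{thm:volume} shows that their orders of vanishing along the special fibre are distances in the extension graph of \cite{LLLM2}. Proposition \ref{prop:change} compares the forms of adjacent types. Apart from one regularity statement, we need equations only at the generic points of the special fibre. We use neither the normality of $R^\tau$ nor the recent theorems of \cite{BLL} on the Breuil--M\'ezard and Serre weight conjectures.

Our treatment of the monodromy condition adapts \cite[\S5]{LLLM} and \cite[\S\S4.2, 7]{MLM}; see \cite{OBW} for ramified fields. The use of Hecke operators in Proposition \ref{prop:support} is a form of the weight cycling of \cite{EGH} and \cite[\S5]{Wild}.

\subsection{Notation}

Let $k$ be the residue field of $K$, of order $q=p^f$, and let $\pi_K$ be a uniformizer. Put $\rK=\GL_3(\cO_K)$ and $\rG=\GL_3(k)$. The ring $\cO$ has uniformizer $\varpi$, residue field $\F$ and fraction field $E$. Valuations satisfy $\val(p)=1$, and a bar denotes reduction modulo $\varpi$. We identify $\cJ=\Hom(k,\F)$ with $\Z/f$. For $j\in\cJ$, let $P_j\in\cO[v]$ be the corresponding image of the Eisenstein polynomial of $\pi_K$ over $W(k)$.

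For a ring $S$, let $\fI(S)\subset\Mat_3(S[\![v]\!])$ be the ring of matrices which are upper triangular modulo $v$. Put $\cI(S)=\fI(S)^\times$, and let $T$ be the diagonal torus. We write $\partial=v\,d/dv$, and $\varphi$ for the $S$-linear map $v\mapsto v^p$.

Extend the standard basis of row vectors by $\mathbf e_{a+3}=v\mathbf e_a$. A monomial matrix $z$ whose nonzero entries are powers of $v$ defines a permutation of $\Z$ by $\mathbf e_az=\mathbf e_{z(a)}$. Let $\Pi$ be the shift $a\mapsto a+1$. For $i\in\Z/3$, let $s_i$ exchange $a$ and $a+1$ for all $a\equiv i$. The $s_i$ generate the affine Weyl group $W_a$, and $\Pi$ normalizes $\cI$.

Our conventions for tame types $\tau=\tau(w,\mu)$ are those of \cite[\S2]{MLM} and \cite{OBW}. Here $w\in S_3^\cJ$ and $\mu\in(\Z^3)^\cJ$, and $\sigma(\tau)$ is the Deligne--Lusztig representation $R_w(\mu)$ of $\rG$. A type always comes with such a presentation, which we record by the matrices $\tld w_j=w_j^{-1}v^{\mu_j}$. The type is \emph{$m$-generic} if
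\[
m<\langle\mu_j,\alpha^\vee\rangle<p-m\quad\text{for all $j$ and all positive roots $\alpha$.}
\]
Replacing a single $\tld w_j$ by $s_l\tld w_j$ gives an \emph{adjacent} type, which is $(m-2)$-generic. We say that it is obtained by \emph{crossing the wall $(j,l)$}.

\section{Lattices in generic Deligne--Lusztig representations}

This section recalls the representation theory of \cite{LLLM2} in the form that we need. It involves only the finite group $\rG$, so the ramification of $K$ plays no role.

\subsection{Combinatorics of types and Serre weights}

Fix a $9$-generic type, and consider the family of types obtained from it by repeated wall crossing. Let $\Lambda_W$ be the weight lattice of $\mathrm{SL}_3$. The members of the family correspond to $\cJ$-tuples of alcoves in $\Lambda_W\otimes\mathbb R$, and crossing the wall $(j,l)$ reflects the $j$-th alcove in its wall of type $s_l$.

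Given an alcove, let $\omega_i$ be the vertex opposite its wall of type $s_i$, and let $\omega_i'$ be the mirror image of $\omega_i$ in that wall. The alcove determines nine elements of $\Lambda_W\times\{0,1\}$:
\[
\sU_i=(\omega_i,1),\qquad \sI_i=(\omega_i,0),\qquad \sO_i=(\omega_i',0)\qquad(i\in\Z/3).
\]
By \cite[Propositions 2.1.3 and 2.3.5]{LLLM2}, the Serre weights which occur in the $3$-generic members of the family are labelled injectively by elements of $(\Lambda_W\times\{0,1\})^\cJ$. For such a member $\tau$, the reduction of $\sigma(\tau)$ is multiplicity free. Its set of constituents $\JH(\tau)$ consists of those $\kappa$ such that every $\kappa_j$ is one of the nine elements of the $j$-th alcove.

Two alcoves which share a wall of type $s_l$ have six of their nine elements in common. The names of these elements change by the rule
\begin{equation}\label{rule}
\sU_i\mapsto\sU_i\ \text{ and }\ \sI_i\mapsto\sI_i\quad(i\neq l),\qquad \sI_l\mapsto\sO_l,\qquad\sO_l\mapsto\sI_l .
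\end{equation}

A weight $\sigma\in\JH(\tau)$ is \emph{upper} if it has the form $(\sU_{i_j})_j$. The graph distance $\dg$ of \cite{LLLM2} is a sum over $j$ of distances between the nine elements. We need the values
\begin{equation}\label{dist}
\dg(\sU_i,\sU_{i'})=\begin{cases}0&i=i'\\2&i\ne i',\end{cases}\qquad
\dg(\sU_i,\sI_{i'})=1,\qquad
\dg(\sU_i,\sO_{i'})=\begin{cases}3&i=i'\\1&i\ne i'.\end{cases}
\end{equation}
Let $\varepsilon_1,\varepsilon_2$ be the fundamental weights, and let $\ell$ be the linear form with $\ell(\varepsilon_1)=\ell(\varepsilon_2)=1$. The \emph{height} of $\kappa=(\omega_j,a_j)_j$ is $\sum_j(2\ell(\omega_j)-a_j)$.

\begin{lemma}\label{lem:star}
Let $\kappa$ occur in a $9$-generic member of the family. The tuples of alcoves which contain $\kappa$ in their list form a set which is connected under adjacency. This set includes:
\begin{enumerate}
\item a type $\tau$ for which no $\kappa_j$ is of the form $\sI_i$, and such that every other element of $\JH(\tau)$ has greater height than $\kappa$;
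\item a principal series type, such that $\kappa$ is the cosocle of a lattice $\Ind_{\mathrm B}^{\rG}\chi$ in it, where $\mathrm B$ is the Borel subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $(\omega,1)$ belongs to the six alcoves with vertex $\omega$. The element $(\omega,0)$ belongs to these and to their six other neighbours. This gives the connectedness.

For (1), use the alcove with vertices $\omega_j+\{0,\varepsilon_1,\varepsilon_2\}$ if $a_j=1$. Use the alcove with vertices $\omega_j+\{\varepsilon_1,\varepsilon_2,\varepsilon_1+\varepsilon_2\}$ if $a_j=0$.

For (2) we use the notation of \cite[\S\S2.1--2.2]{LLLM2}. The highest weight of $\kappa$ is $\lambda_0=\tld u\cdot(\mu_0-\eta+\omega)$, where $\mu_0$ is the origin of the labelling, and it is $7$-deep by \cite[Lemma 4.2.13]{LLLM2}. Acting on the pair $(1,\lambda_0)$ by $\tld u^{-1}$ gives a presentation of $R_1(\lambda_0)$ which belongs to the family. Its weight differs from $\mu_0+\omega$ by a character whose pairings with coroots are at most $4$, so it is $3$-generic. Take $\chi$ to be the lift of the lowest weight of $\kappa$. This character is regular, so the cosocle of $\Ind_{\mathrm B}^{\rG}\chi$ is $\kappa$ by Frobenius reciprocity.
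\end{proof}

\subsection{Relative positions of lattices}

Let $\tau$ be $9$-generic. For $\theta\in\JH(\tau)$, let $\mathrm P_\theta$ be its projective cover over $\cO[\rG]$, so that $\Hom_\rG(\mathrm P_\theta,\sigma(\tau))$ is a line. For stable lattices $L,L'$ in $\sigma(\tau)$, write $[L':L]_\theta=\val(c)$ if $\Hom_\rG(\mathrm P_\theta,L')=c\Hom_\rG(\mathrm P_\theta,L)$.

Let $L_\kappa$ be the image of a nonzero map $\mathrm P_\kappa\to\sigma(\tau)$. Let $L_\kappa^\dagger$ be the largest lattice with $[L_\kappa:L_\kappa^\dagger]_\kappa=0$. Up to homothety, $L_\kappa$ is the unique lattice whose reduction has cosocle $\kappa$, and $L^\dagger_\kappa$ is the unique lattice whose reduction has socle $\kappa$.

\begin{thm}[Le--Le Hung--Levin--Morra]\label{thm:LLLM}
Let $\tau$ be $9$-generic.
\begin{enumerate}
\item If $L_\theta\subset L_\kappa$ is saturated, that is, $L_\theta\not\subset\varpi L_\kappa$, then $p^{\dg(\kappa,\theta)}L_\kappa\subset L_\theta$ and this inclusion is saturated.
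\item If $\sigma$ is upper, then $\ovl L{}_\sigma^\dagger$ embeds in a multiplicity free $\F[\rG]$-module which depends on $\sigma$ but not on $\tau$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 4.1.9(5)]{LLLM2}, with the genericity bound of \cite[Proposition 5.3.2]{Wild}. Part (2) is \cite[Theorem 4.2.7(3) and Proposition 4.2.15]{LLLM2}.

\begin{cor}\label{cor:lattices}
Let $\tau$ be $9$-generic and let $\sigma,\kappa,\theta\in\JH(\tau)$.
\begin{enumerate}
\item We have $[L_\kappa:L_\kappa^\dagger]_\theta=\dg(\kappa,\theta)$.
\item If $L_\kappa\subset L_\sigma$ is saturated, then $[L_\kappa:L_\sigma]_\theta=\frac12\big(\dg(\sigma,\kappa)+\dg(\kappa,\theta)-\dg(\sigma,\theta)\big)$.
\item Let $\sigma$ be upper, and let $\tau'$ be another $9$-generic type containing $\sigma$. Then the modules $\ovl L_\sigma$ for $\tau$ and $\tau'$ have a common quotient $V$, and the two modules $\ovl L{}^\dagger_\sigma$ have a common submodule $V^\dagger$. The constituents of each of $V$ and $V^\dagger$ are $\JH(\tau)\cap\JH(\tau')$.
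\end{enumerate}
\end{cor}

\begin{proof}
Choose $L_\theta\subset L_\kappa$ saturated, so that $[L_\theta:L_\kappa]_\theta=0$. By Theorem \ref{thm:LLLM}(1), $[L_\theta:L_\kappa]_\kappa=\dg(\kappa,\theta)$. Hence $p^{-\dg(\kappa,\theta)}L_\theta\subset L^\dagger_\kappa$ is saturated. This proves (1).

Consider the dual of a representation, twisted by the inverse transpose. Every matrix is conjugate to its transpose, so this duality fixes $\sigma(\tau)$ and all Serre weights. It reverses inclusions of lattices and exchanges $L_\kappa$ and $L_\kappa^\dagger$ up to homothety. Thus $[L_\kappa:L_\sigma]_\theta-[L_\sigma^\dagger:L_\kappa^\dagger]_\theta$ is independent of $\theta$. By (1) this difference equals $2[L_\kappa:L_\sigma]_\theta-\dg(\kappa,\theta)+\dg(\sigma,\theta)$. Evaluating at $\theta=\kappa$ gives (2).

For (3), let $V^\dagger$ be the intersection of the two submodules given by Theorem \ref{thm:LLLM}(2), and let $V$ be its dual.
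\end{proof}

\section{Potentially crystalline deformation rings}

In \S\S\ref{sec:kisin}--\ref{sec:components} we attach a Serre weight to each component of the special fibre of $R^\tau$, and we give coordinates at its generic point. The volume forms are constructed in \S\ref{sec:volume} and compared in \S\ref{sec:change}.

Throughout this section, $\rhobar:G_K\to\GL_3(\F)$ is fixed, and $\tau$ is $m$-generic with $m\geq3e+4$ and $R^\tau\neq0$. By \cite{Kis08}, $R^\tau$ is reduced, $\cO$-flat and equidimensional of relative dimension $9+3ef$, and $R^\tau[1/p]$ is regular. Fix $h\geq3f$ and put
\[
\cR=\cR^\tau=R^\tau[\![y_1,\dots,y_h]\!],\qquad D=9+3ef+h .
\]
A \emph{vertical prime} is a prime which is minimal over $\varpi$. The vertical primes of $\cR$ are the extensions of those of $R^\tau$.

\subsection{Kisin modules}\label{sec:kisin}

We use the standard matrix description of Kisin modules with tame descent data; see \cite[\S\S5.1, 5.4]{MLM} and \cite[\S3]{OBW}. A Kisin module over $S$ of height at most $2$ and type $\tau$, together with an eigenbasis, is given by matrices $(A_j)_{j\in\cJ}$ with
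\[
A_j\in\fI(S),\qquad P_j^2A_j^{-1}\in\fI(S).
\]
Its \'etale $\varphi$-module has bases $\mathfrak f_j$ with $\varphi(\mathfrak f_{j-1})=\mathfrak f_jA_j\tld w_j$. It corresponds to a representation of $G_{K_\infty}$, where $K_\infty=K(\pi_K^{1/p^\infty})$. Put $\Phi_j(X)=\tld w_j\varphi(X)\tld w_j^{-1}$. The changes of eigenbasis are the substitutions $A_j\mapsto X_jA_j\Phi_j(X_{j-1})^{-1}$ with $X\in\cI(S)^\cJ$.

The eigenbasis is $\mathfrak f_jv^{-x_j}$, where the vectors $x_j\in\Z_{(p)}^3$ are defined by $px_{j-1}=\mu_j+w_j(x_j)$. They satisfy $m/p<\langle x_j,\alpha^\vee\rangle<1-m/p$ for positive $\alpha$. We also view $x_j$ as a diagonal matrix. For a matrix $X$ of Laurent series, put
\[
\nu_j(X)=\min_{a,b}\,(\operatorname{ord}_vX_{ab}+x_{j,a}-x_{j,b}).
\]
Then $\nu_j(XY)\geq\nu_j(X)+\nu_j(Y)$ and $\nu_j(\Phi_j(X))=p\,\nu_{j-1}(X)$. We have $\nu_j(X)\geq0$ exactly when $X\in\fI$. We have $\nu_j(X)>0$ exactly when, in addition, $X(0)$ has zero diagonal. Every nonzero value of $\nu_j$ has absolute value greater than $m/p$.

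\begin{lemma}\label{lem:rigid}
Let $\tau'$ be equal or adjacent to $\tau$. Let $(A_j)$ and $(A_j')$ be Kisin modules of height at most $2$ and of types $\tau$ and $\tau'$ over an $\F$-algebra $S$. Then every isomorphism between their \'etale $\varphi$-modules has its matrices in $\cI(S)$.
\end{lemma}

\begin{proof}
Write $\tld w'_j=n_j\tld w_j$, where $n_j$ is $1$ or some $s_l$, so that $\nu_j(n_j^{\pm1})>-1$. The matrices $X_j$ satisfy $\Phi_j(X_{j-1})=n_j^{-1}A_j'^{-1}X_jA_j$. Hence $p\,\nu_{j-1}(X_{j-1})\geq\nu_j(X_j)-2e-1$. Taking the minimum over $j$ gives $\nu_j(X_j)\geq-(2e+1)/(p-1)>-m/p$. So $X_j\in\fI(S)$. The same argument applies to $X_j^{-1}$.
\end{proof}

The projective $R^\tau$-scheme which classifies Kisin lattices of height at most $2$ and type $\tau$ in the universal \'etale $\varphi$-module is therefore a closed subscheme of $\Spec R^\tau$. It contains the generic fibre by \cite{Kis06,Kis08}, so it is all of $\Spec R^\tau$.

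Choose an eigenbasis of the resulting Kisin module over $R^\tau$, and rescale its $3f$ vectors by $1+y_1,\dots,1+y_{3f}$. From now on, $A_j\in\fI(\cR)$ denotes the matrices in this basis. At each closed point of the generic fibre, $A_j$ has elementary divisors $(1,P_j,P_j^2)$ at every root of $P_j$. Since $\cR$ is reduced and flat, the $2\times2$ minors of $A_j$ are divisible by $P_j$, and $\det A_j$ is $P_j^3$ times a unit.

Let $\Fl$ be the projective $\F$-scheme of cosets $\cI A$ in the affine flag variety such that $A\in\fI$, $v^{2e}A^{-1}\in\fI$ and $\det A$ has order $3e$. The $A_j$ define a map $\Spec\ovl\cR\to\Fl^\cJ$. Let $\widehat\cO_{\Fl^\cJ}$ be the completed local ring at the image of the closed point.

\begin{lemma}\label{lem:immersion}
There are $\xi_1,\dots,\xi_{h+9}$ in the maximal ideal of $\cR$ such that $\widehat\cO_{\Fl^\cJ}[\![\xi]\!]\to\ovl\cR$ is surjective.
\end{lemma}

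\begin{proof}
We first show that $H^i(G_K,\operatorname{ad}\rhobar)\to H^i(G_{K_\infty},\operatorname{ad}\rhobar)$ is bijective for $i=0$ and injective for $i=1$. For this we may enlarge $\F$ and pass to the unramified extension of degree $6$. Then $\rhobar$ is a successive extension of characters.

The corresponding rank one subquotients of the Kisin module have height at most $2$. The \'etale $\varphi$-module of such a subquotient has Frobenius exponents $n_j$ satisfying $0\le n_j+x_{j,a_j}-px_{j-1,a_{j-1}}\le2e$. Here the index $a_j$ records the descent datum, and different subquotients have different $a_j$. Thus $0\le n_j-\mu_{j,a_{j-1}}\le2e$.

On inertia, the ratio of two different constituents is therefore a product of fundamental characters with exponents $m_j$ satisfying $e+4<|m_j|<p-e-4$. The cyclotomic character has all exponents equal to $e$. Since $0<|m_j-e|<p-1$ and $0<e<p-1$, no constituent of $\operatorname{ad}\rhobar$ is cyclotomic. For a non-cyclotomic character, restriction to $G_{K_\infty}$ is bijective on $H^0$, and it is injective on $H^1$ by \cite[Lemma 5.4.2]{GLS}. The claim follows by d\'evissage.

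It suffices to show that the tangent vectors of $\ovl\cR$ which map to zero in $\Fl^\cJ$ form a space of dimension at most $h+9$. Let $A_j^0$ be the value of $A_j$ at the closed point. Along such a vector, $A_j=(1+\epsilon Y_j)A^0_j$ with $Y_j\in\fI(\F)$. Impose the $h$ linear conditions that the diagonals of the $Y_j(0)$ vanish and that $y_{3f+1},\dots,y_h$ do not move. Then $\nu_j(Y_j)>m/p$, so the equations
\[
Z_j-A_j^0\,\Phi_j(Z_{j-1})(A_j^0)^{-1}=Y_j
\]
are solved by a convergent geometric series with $\nu_j(Z_j)>0$. The deformation of the Kisin module is thus trivial. By the first part, the deformation of $\rhobar$ is a coboundary.

The coboundaries have dimension $9-h^0$, where $h^0=\dim\End_{G_K}(\rhobar)$. If the coboundary is zero, the tangent vector rescales the eigenbasis by $1+\epsilon t$ with $t$ diagonal. Then $t-Z$ is an endomorphism of the \'etale $\varphi$-module of $\rhobar$, and it determines $t$. These endomorphisms form a space of dimension $h^0$. The total dimension is at most $h+(9-h^0)+h^0$.
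\end{proof}

\subsection{The monodromy condition}

\begin{lemma}\label{lem:monodromy}
There are $H_j\in p^2v^4\Mat_3(\cR[v])$ such that
\begin{equation}\label{monodromy}
P_j\big(\partial A_j-A_j(x_j+H_j)\big)A_j^{-1}\in\fI(\cR).
\end{equation}
\end{lemma}

\begin{proof}
Consider a closed point of the generic fibre. By \cite[\S1.2]{Kis06}, its Kisin module carries a meromorphic derivation $\nabla$ over $\partial$ with $\nabla\varphi=p\varphi\nabla$. The matrix of $\nabla$ in the eigenbasis vanishes at the origin. On the disc $|v|\le|\pi_K|$ its only poles are simple poles at the roots of $P_j$. The matrices $C_j$ of $\nabla$ in the bases $\mathfrak f_j$ thus satisfy $\nu_j(C_j-x_j)>0$ and
\[
C_j=\big(A_j(x_j+H_j^\infty)-\partial A_j\big)A_j^{-1},\qquad\text{where }H_j^\infty=p\,\Phi_j(C_{j-1}-x_{j-1}).
\]
Put $G_j=P_j^2\big((A_jx_j-\partial A_j)A_j^{-1}-x_j\big)$. This lies in $\fI(\cR)$, and $\nu_j(G_j)>0$. Iteration gives
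\[
H_j^\infty=\sum_{n\geq1}p^nZ_{j,n}\prod_{l=1}^n\varphi^l(P_{j-l})^{-2},
\]
where $Z_{j,1}=\Phi_j(G_{j-1})$ and $Z_{j,n+1}=\Phi_j(A_{j-1}Z_{j-1,n}P_{j-1}^2A_{j-1}^{-1})$.

The $Z_{j,n}$ are defined over $\cR$, and $\nu_j(Z_{j,n})>p^{n-1}m\geq nm$. In $\cO[v]/P_j$, each of $v^e$ and $\varphi^l(P_{j-l})$ is $p$ times a unit. The $n$-th term is therefore divisible by $v^{n(m-e)}$ in $\Mat_3(\cR[v]/P_j)$. So the sum has a representative $H_j\in p^2v^4\Mat_3(\cR[v])$ modulo $P_j$.

The left side of \eqref{monodromy}, multiplied by $P_j$, lies in $\fI(\cR)$. It is divisible by $P_j$ at every closed point of the generic fibre, and hence over $\cR$. The quotient lies in $\fI(\cR)$ because $P_j(0)$ is not a zero divisor.
\end{proof}

A point of $\Fl$ has \emph{shape} $z$ if it lies in the cell $\cI\backslash\cI z\cI$. Let $Z_j(z)$ be the closed subscheme of this cell on which
\[
v^e(\partial A-A\ovl x_j)A^{-1}\in\fI .
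\]
By \eqref{monodromy}, every point of $\Spec\ovl\cR$ maps to some $\prod_jZ_j(z_j)$.

We single out nine \emph{special} shapes. We give them the names of the nine elements of an alcove:
\[
\sU_0=\diag(1,v^e,v^{2e}),\qquad
\sI_0=\begin{pmatrix}0&0&v^{2e-1}\\0&v^e&0\\v&0&0\end{pmatrix},\qquad
\sO_0=\diag(v^{2e},v^e,1),
\]
and $\sU_i=\Pi^{-i}\sU_0\Pi^i$, and similarly for $\sI_i$ and $\sO_i$.

\begin{lemma}\label{lem:cells}
Each $Z_j(z)$ is an affine space of dimension at most $3e$. Equality holds exactly when $z$ is special.
\end{lemma}

\begin{proof}
For $1\le a<b\le3$ put $d_{ab}=\big|\lfloor(z(b)-z(a))/3\rfloor\big|$. The length of $z$ is the sum of these three numbers. The points of the cell are uniquely of the form $\cI zu$, where $u\in\cI$ is unipotent for a suitable positive system of roots. The three entries $u_\alpha$ are polynomials. The numbers $d_\alpha$ of their free coefficients are the $d_{ab}$, in some order.

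The defining condition reads $v^e(\partial u-u\ovl x_j)u^{-1}\in z^{-1}\fI z$. It says that, for each $\alpha$, the lowest $\max(0,d_\alpha-e)$ coefficients of
\[
(\partial+\langle\ovl x_j,\alpha^\vee\rangle)u_\alpha+(\text{terms in the entries for lower roots})
\]
vanish. Since $x_j\equiv-w_j^{-1}(\mu_j)$ modulo $p$, genericity lets us solve for the corresponding coefficients of $u_\alpha$. So $Z_j(z)$ is an affine space of dimension $\sum\min(e,d_{ab})$.

The special shapes have all $d_{ab}\geq e$. Conversely, suppose that all $d_{ab}\geq e$. The definition of $\Fl$ gives $a\le z(a)\le a+6e$ and $z(1)+z(2)+z(3)=9e+6$. List these three values in increasing order, with consecutive gaps $g_1,g_2$. The values are distinct modulo $3$, so $g_1\equiv g_2\not\equiv0$ modulo $3$. A gap from $z(a)$ up to $z(b)$ is at least $3e+1$ if $a<b$, and at least $3e-2$ if $a>b$. The bounds on $z(a)$ then leave one pair $(g_1,g_2)$ for each even ordering of the indices, and two pairs for each odd ordering. So there are only nine such $z$.
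\end{proof}

\subsection{Components of the special fibre}\label{sec:components}

In the next lemma we drop the index $j$.

\begin{lemma}\label{lem:chart}
Let $S$ be the completed local ring of $\cR$ at a prime containing $p$. Suppose that $A$ has shape $\sU_i$, $\sI_i$ or $\sO_i$ at this prime, with $0\le i\le2$. Then the coset $\cI(S)\Pi^iA\Pi^{-i}$ contains, respectively, a matrix
\[
\begin{pmatrix}1&b_1&c\\0&P&Pb_2\\0&0&P^2\end{pmatrix},\qquad
\begin{pmatrix}a&ab_1&(ac-P^2)/v\\0&P&Pb_2\\v&vb_1&c\end{pmatrix},\qquad
\begin{pmatrix}P^2&0&0\\vPb_2&P&0\\vc&vb_1&1\end{pmatrix}.
\]
Here $\deg b_1,\deg b_2<e$ and $\deg c<2e$, and $a\in\mathfrak m_S$ satisfies $ac(0)=P(0)^2$. Moreover, with $\delta=0,1,1$ respectively,
\begin{equation}\label{chart}
(\partial+\gamma)c=v^\delta b_2\,(\partial+\gamma')b_1+Pb_3+p^2b_4
\end{equation}
for some $b_3,b_4\in S[v]$ of degree less than $e$ and some constants $\gamma,\gamma'\in\Z_{(p)}$. The elements $\gamma,\gamma+1,\dots,\gamma+2e-1$ are units.
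\end{lemma}

\begin{proof}
Replace $A$ by $\Pi^iA\Pi^{-i}$. We use Weierstrass division by $P$, and the fact that $v$ is not a zero divisor modulo $P$.

For shape $\sU_0$, the $(1,1)$ entry of $A$ and the $(3,3)$ entry of $P^2A^{-1}$ are units. Use the first to reduce the first column to $(1,0,0)^t$. By the condition on minors, the lower right $2\times2$ block is now divisible by $P$. Its upper left entry is $P$ times a unit. Further row operations give the first matrix. The shape $\sO_0$ is treated in the same way, starting from the $(3,3)$ entry.

For shape $\sI_0$, the $(3,1)$ entry is $v$ times a unit. Reduce the first column to $(a,0,v)^t$ with $a\in\mathfrak m_S$, and write the third row as $(v,vb_1,c)$. By the condition on minors, the second row is divisible by $P$, and $A_{12}\equiv ab_1$ modulo $P$. Over the residue field the lower left $2\times2$ minor has order $e+1$, so $A_{22}/P$ is a unit. We may thus assume that the rows are
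\[
r_1=(a,ab_1,A_{13}),\qquad r_2=(0,P,Pb_2),\qquad r_3=(v,vb_1,c).
\]
The determinant shows that $ar_3-vr_1=(0,0,\epsilon P^2)$ with $\epsilon$ a unit. Adding a multiple of this vector to any row is an operation in $\cI(S)$, and so is adding a multiple of $vr_2$ to $r_3$. We use these operations to reduce the degrees of $b_1,b_2,c$ and to make $\epsilon$ constant, restoring $A_{12}=ab_1$ with $r_2$. Scaling $r_1$ gives $\epsilon=1$.

Now invert $p$ and complete along $P$. The original matrix $A$ then has the same row span as
\[
\diag(1,P,P^2)\,u\,n,\qquad u=\begin{pmatrix}1&b_1&v^{-\delta}c\\0&1&b_2\\0&0&1\end{pmatrix},
\]
where $n=\Pi^i$ in the first two cases and $n=s_0\Pi^i$ in the third. Put $x'=nxn^{-1}-(\partial n)n^{-1}$ and $H'=nHn^{-1}$. Then $H'$ is divisible by $p^2v$. By \eqref{monodromy}, the $(1,3)$ entry of $(\partial u-u(x'+H'))u^{-1}$ is divisible by $P$. Multiplying this entry by $v^\delta$ gives \eqref{chart}, with $\gamma=x'_1-x'_3-\delta$ and $\gamma'=x_1'-x_2'$. Modulo $p$, the constant $\gamma$ differs from some $\langle\mu,\alpha^\vee\rangle$ by an integer of absolute value at most $4$. Genericity gives the last assertion.
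\end{proof}

Modulo $\varpi$, and with $a=0$, the formulas of Lemma \ref{lem:chart} are the equations of Lemma \ref{lem:cells}. Thus the $3e$ coefficients of $b_1,b_2,b_3$ are coordinates on $Z_j(z)$.

\begin{prop}\label{prop:components}
Let $\fq$ be a vertical prime of $\cR$, of shape $(z_j)_j$.
\begin{enumerate}
\item Every $z_j$ is special, and $\fq$ maps to the generic point of $\prod_jZ_j(z_j)$. We have $\cR/\fq=B_0[\![\xi]\!]$, where $B_0$ is the image of $\widehat\cO_{\Fl^\cJ}$.
\item The ring $\cR_\fq$ is a discrete valuation ring with uniformizer $\varpi$. If $z_j=\sI_i$, the diagonal entries of $A_j(0)$ have valuations $(1,1,1)$. Otherwise $z_j=\diag(v^{en_1},v^{en_2},v^{en_3})$, and they have valuations $(n_1,n_2,n_3)$.
\item Suppose that all vertical primes on some irreducible component of $\Spec\cR$ have the same shape $(z_j)_j$, and that no $z_j$ is of the form $\sI_i$. Then $\cR$ is regular.
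\end{enumerate}
\end{prop}

\begin{proof}
Let $Z$ be the reduced closure of the image of $\fq$ in $\Fl^\cJ$. By Lemma \ref{lem:immersion}, the $D$-dimensional domain $\cR/\fq$ is a quotient of $\widehat\cO_Z[\![\xi]\!]$. So $\dim Z\geq3ef$. By Lemma \ref{lem:cells} we have equality, and $\cR/\fq$ is the quotient by a minimal prime. This proves (1).

For (2), apply Lemma \ref{lem:chart} at $\fq$. If $z_j=\sI_i$, then $b_3(0)$ is a coordinate on $Z_j(z_j)$, so it is a unit by (1). The constant term of \eqref{chart} shows that $c(0)$ is $p$ times a unit. The same then holds for $a$. In all cases, therefore, the map $\Spec\cR_\fq/\varpi\to\Fl^\cJ$ factors through $Z$. So $\cR_\fq/\varpi$ is a quotient of the localization of $\widehat\cO_Z[\![\xi]\!]$ at a minimal prime. That localization is a field, since $Z$ is reduced and excellent. The valuations can be read from the three matrices.

For (3), note that the diagonal entries of $A_j(0)$ are units in $\cR[1/p]$. An entry of valuation $0$ at every vertical prime of the component is a unit on the normalization of that component. It is therefore a unit in $\cR$. The same applies to the diagonal entries of $(P_j^2A_j^{-1})(0)$. So the shape at the closed point has the entries $1$ and $v^{2e}$ in the same diagonal positions as $z_j$, and hence it equals $z_j$.

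By Lemma \ref{lem:chart} at the maximal ideal, $\Spec\ovl\cR$ now maps into the smooth scheme $\prod_jZ_j(z_j)$. Lemma \ref{lem:immersion} makes $\ovl\cR$ a quotient of a regular local ring of dimension $D$. So $\ovl\cR$ is regular, and hence so is $\cR$.
\end{proof}

\begin{defn}
For a vertical prime $\fq$, let $\kappa_\fq\in\JH(\tau)$ be the weight whose components have the same names as the components of the shape of $\fq$. Let $\val_\fq$ be the valuation at $\fq$.
\end{defn}

By Proposition \ref{prop:components}(2), $\cR$ is regular in codimension one. Its normalization $\tld\cR$ consists of those elements of $\cR[1/p]$ which are integral at every vertical prime. It is a product of normal local domains $\tld\cR_C$, one for each irreducible component $C$ of $\Spec\cR$. Each vertical prime lies on a unique $C$.

\subsection{Volume forms}\label{sec:volume}

Let $R^\square$ be the unrestricted framed deformation ring of $\rhobar$. Choose a power series ring $\cP$ over $\cO$ which surjects onto $R^\square[\![y]\!]$, and let $\omega_\cP$ be its module of continuous differential forms of top degree. Let $c_0$ be the codimension of $\cR$ in $\cP$, and put $\omega_\cR=\Ext^{c_0}_\cP(\cR,\omega_\cP)$.

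The module $\widehat\Omega_{\cR/\cO}$ of continuous differentials is locally free of rank $D$ on the generic fibre and at each vertical prime. On this locus the fundamental local isomorphism identifies $\omega_\cR$ with $\bigwedge^D\widehat\Omega_{\cR/\cO}$, compatibly with reduction modulo $\varpi$. In particular, the line $\omega(\fq)=\omega_{\cR,\fq}/\varpi$ is the space of rational top forms on $\cR/\fq$. It depends only on $\fq$ as a prime of $\cP$.

\begin{thm}\label{thm:volume}
For each upper weight $\sigma\in\JH(\tau)$ there is a generator $g_\sigma$ of $\omega_\cR[1/p]$ such that
\[
\val_\fq(g_\sigma)=\dg(\sigma,\kappa_\fq)\quad\text{for all vertical primes $\fq$.}
\]
These generators can be chosen so that the ratio of any two is the square of a unit of $\cR[1/p]$.
\end{thm}

\begin{proof}
\emph{Step 1: construction.} Fix $j$ and drop it from the notation. Let $\Lambda_i$ be the $\cR[\![v]\!]$-span of the row vectors $\mathbf e_a$ with $a>i$. The module $Q_i=\Lambda_i/\Lambda_iA$ is free of rank $3e$ over $\cR$, and it depends only on the coset $\cI A$. The module $Q=Q_i[1/p]$ is independent of $i$. Let $\beta_i$ be a basis of $\det Q_i$.

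At each root $\pi$ of $P$, the row span of $A$ defines a flag $F_1\subset F_2\subset F_3$ over the generic fibre. If the row span is that of $\diag(1,P,P^2)u$, then $F_a$ is spanned by the first $a$ rows of $u(\pi)$. We obtain a map from $\Spec\cR[1/p]$ to a product $X$ of $e$ flag varieties. The line bundle $\det Q$ is the pullback of
\[
\mathcal L=\bigotimes_\pi\det(F_3/F_1)\otimes F_3/F_2,
\]
and $\omega_X\otimes\mathcal L^2$ is trivial. Let $\Theta$ be a nowhere vanishing section of this bundle. It is unique up to a scalar.

A point of the big cell of $X$ is an upper unipotent matrix $u$ with entries taken modulo $P$. Let $du$ be the wedge of the differentials of its $3e$ coefficients. Let $\Delta$ be the wedge of the vectors $v^n\mathbf e_2$ for $0\le n<e$ and $v^n\mathbf e_3$ for $0\le n<2e$. Then $du\otimes\Delta^2$ vanishes nowhere on this affine space, so we may normalize $\Theta=du\otimes\Delta^2$. The permutation $(13)$ preserves $\Theta$ up to sign. So the same formula holds up to sign on the opposite cell, with $u$ lower unipotent and with $\mathbf e_1$ in place of $\mathbf e_3$.

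Right multiplication by $\Pi$ multiplies $\Theta$ by a scalar. Since $\Pi^3=v$ acts on $(\det Q)^2$ by $P(0)^6$, this scalar has valuation $2$. The $3e$-forms
\[
g_i(A)=p^{2i-e}\,\Theta\,\beta_i^{-2}
\]
therefore satisfy $g_{i+1}(A)=g_i(\Pi A\Pi^{-1})$ and $g_{i+3}=g_i$, up to constant units and the choice of the $\beta_i$. For $\sigma=(\sU_{i_j})_j$ we put
\[
g_\sigma=\bigwedge_jg_{i_j}(A_j)\wedge d\xi_1\wedge\dots\wedge d\xi_{h+9}.
\]
The assertion about ratios is clear.

\emph{Step 2: the generic fibre.} Suppose that $g_\sigma$ vanishes at a point $\cR\to\cO'$, where $\cO'$ is the ring of integers of a finite extension of $E$. Then some nonzero derivation $\mathrm D:\cR\to\cO'$ kills the $\xi_a$ and does not move any of the flags. Scale $\mathrm D$ so that its reduction is nonzero.

Fix $j$ and a root $\pi$ of $P$. To first order, and after completing at $\pi$, write $A=g\diag(1,P,P^2)un$. Here $g$ is invertible, $n$ is a permutation matrix, and $u$ is upper unipotent with $u_{12},u_{23}$ independent of $v$ and $u_{13}=c+c'P$. By \eqref{monodromy},
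\[
c'\,\partial P=\big(un(x+H)n^{-1}u^{-1}\big)_{13}\quad\text{at }v=\pi .
\]
Apply $\mathrm D$, which kills $u(\pi)$. The polar part of $Y=(\mathrm DA)A^{-1}$ is that of $P^{-1}(\mathrm Dc')\,gE_{13}g^{-1}$, where $E_{13}$ is the elementary matrix. So $PY$ is regular at the roots of $P$, and
\[
\partial P\cdot PY\equiv A\,(\mathrm DH)\,P^2A^{-1}\pmod P .
\]
The right side is divisible by $p^2v$. Since $p\nmid e$, the element $\partial P$ is $p$ times a unit in $\cO[v]/P$. Hence $Y-pvY'/P$ is regular at the roots of $P$ for some $Y'\in\Mat_3(\cO'[v])$. This matrix lies in $P^{-2}\fI(\cO')$, so it lies in $\fI(\cO')$.

The reduction of $\mathrm D$ thus maps to zero in the tangent space of $\Fl^\cJ$, and it kills the $\xi_a$. This contradicts Lemma \ref{lem:immersion}.

\emph{Step 3: the vertical primes.} Use the coordinates of Lemma \ref{lem:chart} at $\fq$. By Proposition \ref{prop:components}, the differentials of the $\xi_a$ and of the coefficients of $b_1,b_2,b_3$, for all $j$, form a basis of $\widehat\Omega_{\cR/\cO}\otimes S$. By Step 1 we may assume that the shape of $A_j$ is $\sU_0$, $\sI_0$ or $\sO_0$.

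Write $\partial P-eP=p\epsilon$, where $\deg\epsilon<e$ and $\epsilon(0)$ is a unit. With $b=(\partial+\gamma+e)^{-1}b_3$ we have
\[
(\partial+\gamma)^{-1}(Pb_3)=Pb-p\,(\partial+\gamma)^{-1}(\epsilon b).
\]
The linear map $b_3\mapsto(\partial+\gamma)^{-1}(\epsilon b)\bmod P$ is invertible over $\cO$, because modulo $\varpi$ it is triangular with unit diagonal entries. Now \eqref{chart} gives
\[
db_1\wedge db_2\wedge d(c\bmod P)=p^e\epsilon_0\big(db_1\wedge db_2\wedge db_3+O(p)\big),\qquad\epsilon_0\in\cO^\times.
\]
Here $db_a$ denotes the wedge of the differentials of the coefficients of $b_a$.

Multiplication by $v$ on $\cO[v]/P$ has determinant $\pm P(0)$. This gives the column $\val(du)$ of the following table.
\[
\begin{array}{c|c|c|c|c}
\text{shape}&\text{entries of }u&\val(du)&\val(\beta_i/\Delta),\ i=0,1,2&\val(g_i),\ i=0,1,2\\\hline
\sU_0&b_1,\ b_2,\ c&e&0,\ 0,\ 1&0,\ 2,\ 2\\
\sI_0&b_1,\ b_2,\ c/v&e-1&-1,\ 0,\ 1&1,\ 1,\ 1\\
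\sO_0&vb_1,\ vb_2,\ vc&e+3&0,\ 2,\ 3&3,\ 1,\ 1
\end{array}
\]
For the next column, first exclude the case of shape $\sI_0$ with $i=0$. Then a basis of $Q_i$ is obtained from the vectors defining $\Delta$, by multiplying the vectors $v^n\mathbf e_a$ with $a\le i$ by $v$. (For shape $\sI_0$, use $ar_3-vr_1=P^2\mathbf e_3$.) The wedge of this basis is $\pm P(0)^n\Delta$, with $n$ as in the table.

In the excluded case, a basis of $Q_0$ is obtained by replacing $v^{2e-1}\mathbf e_3$ by $\mathbf e_1$. The relation given by the first row shows that $\Delta$ is $\pm a$ times its wedge, and $\val(a)=1$.

The last column follows from the definition of $g_i$, and it agrees with \eqref{dist}.
\end{proof}

Write $\ovl g_{\sigma,\fq}\in\omega(\fq)$ for the reduction of $p^{-\dg(\sigma,\kappa_\fq)}g_\sigma$. If $z_j\neq\sI_{i_j}$ for all $j$, Step 3 also shows that
\begin{equation}\label{leading}
\ovl g_{\sigma,\fq}=\bigwedge_j\big(\Omega_j\,\ovl\beta{}_{j,i_j}^{-2}\big)\wedge d\xi_1\wedge\dots\wedge d\xi_{h+9},
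\end{equation}
where $\Omega_j$ is a nowhere vanishing section of $\omega_{Z_j(z_j)}\otimes(\det Q_{i_j})^2$. Since $Z_j(z_j)$ is an affine space, this property determines $\Omega_j$ up to a scalar.

\subsection{Change of type}\label{sec:change}

\begin{prop}\label{prop:change}
Let $\tau$ and $\tau'$ be $(3e+4)$-generic and adjacent across the wall $(j_0,l)$. Let $\fq\subset\cP$ be a vertical prime of both $\cR^\tau$ and $\cR^{\tau'}$, with shapes $(z_j)$ and $(z'_j)$.
\begin{enumerate}
\item We have $z_j'=z_j$ for $j\neq j_0$, and $z_{j_0}\mapsto z'_{j_0}$ is one of the moves \eqref{rule}. Hence $\kappa_\fq$ is the same Serre weight for both types.
\item There is an upper weight $\sigma\in\JH(\tau)\cap\JH(\tau')$ for which the two forms $\ovl g_{\sigma,\fq}$ differ by a unit of the normalization of $\cP/\fq$.
\end{enumerate}
\end{prop}

\begin{proof}
The valuations in Theorem \ref{thm:volume} determine $g_\sigma$ up to $\tld\cR^\times$, so we are free to choose the eigenbases. By Lemma \ref{lem:rigid} we may arrange that $A_j'\tld w_j'=A_j\tld w_j$ over $\cP/\fq$. Then $A'_j=A_j$ for $j\neq j_0$, and $A'_{j_0}=A_{j_0}s_l$. Write $z=z_{j_0}$ and $z'=z'_{j_0}$.

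By the Bruhat decomposition, either $z'=zs_l$, or $z'=z$ and $zs_l$ is shorter than $z$. The only special shapes which differ by $s_l$ on the right are $\sI_l$ and $\sO_l=\sI_ls_l$. Right multiplication by $s_l$ shortens $\sU_i$ and $\sI_i$ exactly when $l\neq i$, and it shortens $\sO_i$ exactly when $l=i$.

To prove (1) it remains to exclude $z=z'=\sO_l$. We may take $l=0$. Then $c(0)=0$ modulo $\varpi$ by \eqref{chart}. The third matrix of Lemma \ref{lem:chart}, multiplied on the right by $s_0$, is therefore the second matrix with $a=c(0)=0$. So $z'=\sI_0$.

For (2), choose $i_j$ so that neither $z_j$ nor $z'_j$ equals $\sI_{i_j}$, and so that $i_{j_0}\neq l$. This is possible by (1). Then $\sigma=(\sU_{i_j})_j$ belongs to both types, and \eqref{leading} applies to both forms.

The matrix $s_l$ preserves $\Lambda_{i_{j_0}}$, so it identifies the bundles $Q_{i_{j_0}}$ of the two types. The two choices of each $\ovl\beta_{j,i_j}$ thus differ by a unit of $\cP/\fq$. The two systems $\xi$ are both coordinates on $\cP/\fq$ over $B_0$, so their Jacobian is a unit. For $j\neq j_0$ the two sections $\Omega_j$ are proportional. It remains to compare $\Omega=\Omega_{j_0}$ with the pullback $\Omega'$ of its counterpart under $A\mapsto As_l$.

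This map identifies the closures of the two affine spaces, because $\fq$ maps to the generic point of each. So $\Omega'/\Omega$ is an invertible function on the open subset $Z^\circ\subset Z_{j_0}(z)$ where $As_l$ has shape $z'$. If $z\neq z'$, we may assume by symmetry that $z=\sI_l$. Then $Z^\circ$ is the whole affine space, and the ratio is constant.

Otherwise, after conjugating by a power of $\Pi$, we have $z=z'\in\{\sU_0,\sI_0\}$ and $l\in\{1,2\}$. Then $Z^\circ$ is the locus $b_l(0)\neq0$. Hence $\Omega'/\Omega$ is a constant times $b_l(0)^n$ for some $n\in\Z$.

Let $t\in T$ act by right translation. It multiplies $b_1,b_2,b_3$ by $t_2/t_1$, $t_3/t_2$, $t_3/t_1$. It pulls back the basis of $\det Q_i$ found in Step 3 to its multiple by $t_2^{-e}t_3^{-2e}$. So it multiplies $\Omega$ by $\det(t)^{-2e}$. This character is invariant under $s_l$, so $t$ multiplies $\Omega'$ by the same factor. Therefore $n=0$.
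\end{proof}

\section{Breuil's conjecture}

We first prove the conjecture for abstract patching functors, and we deduce the global statements in \S\ref{sec:global}. Fix a $(7e+6)$-generic type $\tau_0$ with $R^{\tau_0}\neq0$. Let $\cT$ be the set of types which can be joined to $\tau_0$ by a chain of adjacent types $\tau$, all with $R^\tau\neq0$.

\begin{lemma}\label{lem:generic}
The set $\cT$ is finite, and its members are $(3e+6)$-generic. In particular they are $9$-generic.
\end{lemma}

\begin{proof}
We use induction along a chain. The next type $\tau$ is $(3e+4)$-generic by adjacency, so $\rhobar$ has a Kisin module $(A'_j)$ of type $\tau$. Let $(A_j)$ be its Kisin module of type $\tau_0$. By Lemma \ref{lem:rigid}, applied along the chain, the isomorphism between their \'etale $\varphi$-modules has matrices $X_j\in\cI(\F)$.

Write the presentation of $\tau$ as $(n_j\tld w_j)$, where $(\tld w_j)$ is that of $\tau_0$. Then $n_j\Phi_j(X_{j-1})=A_j'^{-1}X_jA_j$. Hence $v^{2e}n_j^{\pm1}\in\fI(\F)$. So the entries of $\mu_j$ change by at most $2e$, and its pairings with coroots change by at most $4e$.
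\end{proof}

\begin{rmk}\label{rmk:gen}
This lemma is the only place where the bound $7e+6$ is used. If $e=1$ and $\rhobar$ is $11$-generic, its conclusion holds for presentations compatible with that of $\rhobar$, as in \cite[\S5.3]{Wild}. So our results also hold under that hypothesis.
\end{rmk}

\subsection{Supports for patching functors}

Write $\ind$ for compact induction from $\rK$ to $\GL_3(K)$.

\begin{defn}\label{def:patching}
A \emph{patching functor} for $\rhobar$ is an exact $\cO$-linear functor $M$ from finitely generated $\cO[\rG]$-modules to finitely generated $R^\square[\![y_1,\dots,y_h]\!]$-modules, with the following properties.
\begin{enumerate}
\item If $\tau$ is $1$-generic and $L\subset\sigma(\tau)$ is a lattice, then $M(L)$ is zero or a maximal Cohen--Macaulay $\cR^\tau$-module. If $V$ is killed by $\varpi$, then $M(V)$ is zero or Cohen--Macaulay of dimension $D$.
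\item The functor $M$ extends to equivariant maps $\ind L\to\ind L'$. For a principal series type $\tau$, each $\phi\in\End(\ind\sigma(\tau))$ acts on $M(L)[1/p]$ through an element of $R^\tau[1/p]$. The value of this element at a closed point is the eigenvalue of $\phi$ on the representation which local Langlands attaches to that point.
\end{enumerate}
\end{defn}

There is no condition on ranks. Fix such a functor. Adjoining variables, we may assume that $h\geq3f$.

We will use the following observation several times. Let $\tau\in\cT$, let $\fq$ be a vertical prime of $\cR^\tau$, and let $\kappa\in\JH(\tau)$ satisfy $M(\kappa)_\fq\neq0$. If $\tau'$ is adjacent to $\tau$ and contains $\kappa$, then $M(\kappa)$ is an $\ovl\cR{}^{\tau'}$-module. So $\tau'\in\cT$, and $\fq$ is a vertical prime of $\cR^{\tau'}$ for dimension reasons. By Lemma \ref{lem:star}, the same holds for every tuple of alcoves containing $\kappa$.

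\begin{prop}\label{prop:support}
Let $\tau\in\cT$, let $\kappa\in\JH(\tau)$, and let $\fq$ be a vertical prime of $\cR^\tau$. If $M(\kappa)_\fq\neq0$, then $\kappa=\kappa_\fq$.
\end{prop}

\begin{proof}
Let $(z_j)$ be the shape of $\fq$. By the observation and Proposition \ref{prop:change}(1), whenever $\kappa_j$ survives a wall crossing under \eqref{rule}, so does $z_j$.

If $\kappa_j=\sI_i$, it survives all three crossings, so $z_j=\sI_{i'}$ for some $i'$. If $i'\neq i$, then crossing the wall $(j,i')$ gives $\kappa_j=\sI_i$ and $z_j=\sO_{i'}$, which we have just excluded. So $z_j=\sI_i$. The case $\kappa_j=\sO_i$ reduces to this one by crossing the wall $(j,i)$.

If $\kappa_j=\sU_i$, it survives two crossings. The same reasoning gives $z_j\in\{\sU_i,\sI_i\}$. This alternative does not change as $\tau$ moves among the types containing $\kappa$. So it suffices to exclude the shapes $\sI_i$ when $\tau$ is the principal series type of Lemma \ref{lem:star}(2).

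Let $L=\Ind_{\mathrm B}^{\rG}\chi$ have cosocle $\kappa$. For each of the two $3$-cycles there is a standard intertwining operator $L\to\Ind_{\mathrm B}^{\rG}\chi'$, and it is nonzero modulo $\varpi$. The image of its reduction has $\kappa$ as a quotient. So the induced map on $M(-)_\fq$ is nonzero modulo $\varpi$.

An element normalizing the Iwahori subgroup gives an isomorphism $\ind\Ind_{\mathrm B}^{\rG}\chi'\cong\ind L$. The two composites are endomorphisms of $\ind L$. Up to units, they are the Hecke operators of $\diag(\pi_K,1,1)$ and $\diag(1,1,\pi_K^{-1})$, or those of the two inverses, according to the convention for the action. By Definition \ref{def:patching}(2) they act by scalars. These scalars preserve $M(L)_\fq$ and are nonzero modulo $\varpi$, so they are units at $\fq$.

Up to a root of unity, the product of the two scalars is $q^2\alpha/\alpha'$, where $\alpha$ and $\alpha'$ are two of the eigenvalues of $\varphi^f$ on the filtered $\varphi$-module. Hence $\val_\fq(\alpha'/\alpha)=2f$. Each eigenvalue is a product over $j$ of one diagonal entry of $A_j(0)$. By Proposition \ref{prop:components}(2), each $j$ contributes at most $2$ to this valuation, and it contributes $0$ if $z_j=\sI_i$. So no $z_j$ is of this form.
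\end{proof}

If $[L':L]_{\kappa_\fq}=0$, then $\kappa_\fq$ does not occur in $(L+L')/(L\cap L')$. So the proposition gives, for all lattices $L,L'\subset\sigma(\tau)$,
\begin{equation}\label{local}
M(L')_\fq=c\,M(L)_\fq\qquad\text{if }\val(c)=[L':L]_{\kappa_\fq}.
\end{equation}

\subsection{Freeness for patching functors}

A maximal Cohen--Macaulay $\cR^\tau$-module is the intersection of its localizations at the primes of height one. It is therefore a reflexive module over $\tld\cR^\tau$.

\begin{thm}\label{thm:free}
Let $\tau\in\cT$ and let $\sigma\in\JH(\tau)$ be upper. Then $M(L_\sigma)$ is a projective $\tld\cR^\tau$-module.
\end{thm}

The proof has three steps. We show that the module does not depend on $\sigma$, that freeness passes across a wall, and that a regular deformation ring can always be reached.

\begin{lemma}\label{lem:independent}
Up to isomorphism, $M(L_\sigma)$ does not depend on the upper weight $\sigma\in\JH(\tau)$.
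\end{lemma}

\begin{proof}
By Theorem \ref{thm:volume}, $g_{\sigma'}/g_\sigma=t^2$ for a unit $t$ of $\cR^\tau[1/p]$. By \eqref{local} and Corollary \ref{cor:lattices}(2), the modules $M(L_{\sigma'})$ and $tM(L_\sigma)$ agree in codimension one once $L_{\sigma'}$ is suitably scaled. Both are reflexive, so they are equal.
\end{proof}

A \emph{modular pair} $(\tau,C)$ consists of a type $\tau\in\cT$ and an irreducible component $C$ of $\Spec\cR^\tau$ in the support of $M(L_\sigma)$. Call it \emph{free} if the corresponding summand $M(L_\sigma)_C$ is free over $\tld\cR^\tau_C$. Two modular pairs are \emph{neighbours} if their types are adjacent and their components contain a common vertical prime.

\begin{prop}\label{prop:step}
A neighbour of a free modular pair is free.
\end{prop}

\begin{proof}
Let $(\tau',C')$ be free, and let $(\tau,C)$ be a neighbour, with common vertical prime $\fq$. Put $\kappa=\kappa_\fq$, choose $\sigma$ as in Proposition \ref{prop:change}(2), and put $n=\dg(\sigma,\kappa)$. For the type $\tau$ set
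\[
N=M(L_\sigma),\qquad N^*=\Hom_{\cR^\tau}(M(L^\dagger_\sigma),\omega_{\cR^\tau})=\Ext^{c_0}_\cP(M(L_\sigma^\dagger),\omega_\cP).
\]
By \eqref{local} and Corollary \ref{cor:lattices}(1), at each vertical prime $\fq_1$ we have $N_{\fq_1}=p^{\dg(\sigma,\kappa_{\fq_1})}M(L_\sigma^\dagger)_{\fq_1}$. By Theorem \ref{thm:volume}, the pairing
\[
\langle\phi,u\rangle=\phi(u)/g_\sigma\qquad(\phi\in N^*,\ u\in N)
\]
is therefore integral and perfect at every prime of height one. So it takes values in $\tld\cR^\tau$. Since $N^*$ is reflexive, the pairing identifies it with the $\tld\cR^\tau$-dual of $N$. Define $N'$ and $N'^*$ in the same way for $\tau'$.

We compute the pairing modulo $\fq$. Let $V$ and $V^\dagger$ be as in Corollary \ref{cor:lattices}(3). Both contain $\kappa$. Put $M(V^\dagger)^\vee=\Ext^{c_0}_{\ovl\cP}(M(V^\dagger),\omega_\cP/\varpi)$. Duality is exact on Cohen--Macaulay modules of a fixed dimension, and it commutes with reduction modulo $\varpi$. So we have surjections
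\[
N\twoheadrightarrow M(V)\twoheadleftarrow N',\qquad N^*\twoheadrightarrow M(V^\dagger)^\vee\twoheadleftarrow N'^* .
\]
By Proposition \ref{prop:support}, $N_\fq/\varpi=M(V)_\fq$ and $M(L_\sigma^\dagger)_\fq/\varpi=M(V^\dagger)_\fq$. Multiplication by $p^{-n}$ induces an isomorphism $\psi:M(V)_\fq\to M(V^\dagger)_\fq$. The localization of $M(V^\dagger)^\vee$ at $\fq$ is $\Hom(M(V^\dagger)_\fq,\omega(\fq))$. If $\ovl u$ and $\ovl\phi$ are the images of $u$ and $\phi$, then
\begin{equation}\label{reduction}
\langle\phi,u\rangle\equiv\ovl\phi(\psi\ovl u)/\ovl g_{\sigma,\fq}\pmod\fq .
\end{equation}

We claim that the maps $\psi$ for $\tau$ and $\tau'$ differ by an element of $\F^\times$. Let $\iota$ generate $\Hom_\rG(\mathrm P_\kappa,L_\sigma)$. Then $p^{-n}\iota$ generates $\Hom_\rG(\mathrm P_\kappa,L_\sigma^\dagger)$. These two maps induce bases $\iota_1$ and $\iota_2$ of the lines $\Hom_\rG(\mathrm P_\kappa,V)$ and $\Hom_\rG(\mathrm P_\kappa,V^\dagger)$. The map $M(\iota_1)_\fq$ is surjective, and $\psi\circ M(\iota_1)_\fq=M(\iota_2)_\fq$. The two lines do not depend on the type, so the claim follows.

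Choose dual bases $(u'_a)$ and $(\phi'_a)$ of $N'_{C'}$ and $N'^*_{C'}$, with $1\le a\le d$. Choose $u_a\in N$ and $\phi_a\in N^*$ with the same images in $M(V)$ and $M(V^\dagger)^\vee$. Apply \eqref{reduction} to both types. By the claim and Proposition \ref{prop:change}(2), the reduction of $\det(\langle\phi_a,u_b\rangle)$ modulo $\fq$ is a unit of the normalization of $\cP/\fq$. Hence this determinant is a unit in the local ring $\tld\cR^\tau_C$.

It follows that $N_C$ has a free direct summand of rank $d$. But $N_C$ is torsion free, and its rank is the dimension of $M(V)_\fq$ over the residue field at $\fq$, which is $d$. So $N_C$ is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Fix a modular pair. Consider all modular pairs $(\tau,C)$ which can be joined to it by a chain of neighbours, and all vertical primes $\fq\in C$. There are finitely many, by Lemma \ref{lem:generic}. For each of them $M(\kappa_\fq)_\fq\neq0$, by Proposition \ref{prop:support}. Choose $(\tau,C)$ and $\fq$ so that $\kappa=\kappa_\fq$ has maximal height.

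Move through types containing $\kappa$ to the type $\tau_1$ of Lemma \ref{lem:star}(1). At each step take the component which contains $\fq$. This gives a chain of neighbours ending at a modular pair $(\tau_1,C_1)$. All other weights of $\tau_1$ are higher than $\kappa$. By maximality, every vertical prime on $C_1$ therefore has weight $\kappa$.

By Proposition \ref{prop:components}(3), $\cR^{\tau_1}$ is regular. So $(\tau_1,C_1)$ is free, by the Auslander--Buchsbaum formula. By Proposition \ref{prop:step}, the pair we started from is free.
\end{proof}

\subsection{Gauges for patching functors}

Let $\tau=\tau_0$. Fix an upper weight $\sigma$, and fix saturated inclusions $L_\kappa\subset L_\sigma$ for all $\kappa\in\JH(\tau)$. Let $\tld R^\tau\subset R^\tau[1/p]$ be the normalization of $R^\tau$. Let $J_\kappa\subset\tld R^\tau$ be the ideal of all $a$ such that
\[
\val_\fq(a)\geq\tfrac12\big(\dg(\sigma,\kappa)+\dg(\kappa,\kappa_\fq)-\dg(\sigma,\kappa_\fq)\big)\quad\text{for all vertical primes $\fq$.}
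\]
This ideal contains a power of $p$, and its definition involves only $\rhobar$ and $\tau$. It is the analogue of the ideal in \cite[\S5.2]{LLLM2}.

\begin{defn}\label{def:lattice}
Let $\rho:G_K\to\GL_3(\cO)$ be a point of $R^\tau$. It extends uniquely to a homomorphism $\rho:\tld R^\tau\to\cO$. We put
\[
\sigma(\tau)^0_\rho=\sum_{\kappa\in\JH(\tau)}\rho(J_\kappa)^{-1}L_\kappa .
\]
\end{defn}

\begin{thm}\label{thm:gauge}
For every patching functor $M$ and every $\kappa\in\JH(\tau)$, we have $M(L_\kappa)=J_\kappa M(L_\sigma)$.
\end{thm}

\begin{proof}
The two modules agree in codimension one, by \eqref{local} and Corollary \ref{cor:lattices}(2). The left side is reflexive. So is the right side, because $J_\kappa\tld\cR^\tau$ is divisorial and $M(L_\sigma)$ is projective by Theorem \ref{thm:free}.
\end{proof}

\subsection{Global applications}\label{sec:global}

We return to the setting of \S\ref{intro:lattice}, with $\ovl r(G_{F(\zeta_p)})$ adequate. We use the patching construction of \cite[\S2]{CEGGPS}, in the version for arbitrary level given in \cite[Appendix A]{MLM}. For $U^\wp$ sufficiently small, it provides the following.
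\begin{itemize}
\item A complete local $\cO$-algebra $R_\infty$, finite over some $R^\square[\![y_1,\dots,y_h]\!]$, and a homomorphism $R_\infty\to\cO$ which is determined by $r$ and restricts to $\rho$ on $R^\square$.
\item A patching functor $M$, in the sense of Definition \ref{def:patching}, which takes values in $R_\infty$-modules.
\item Isomorphisms, natural in the lattice $L$,
\begin{equation}\label{fibre}
\Hom_\rK(L,\tld H[\lambda])\cong\Hom_{R_\infty}(M(L),\cO).
\end{equation}
\end{itemize}
Here $R_\infty=R^\square\widehat\otimes R'$, where $R'$ is a power series ring over the completed tensor product of the local deformation rings at the other bad places. At the other places above $p$, these are potentially semistable deformation rings. The variables $y_a$ come from a Noether normalization of $R'$. The patched module is projective over $S_\infty[\![\rK]\!]$ for a regular ring $S_\infty$ of dimension $D+1$, which gives exactness and the Cohen--Macaulay properties. The assertions about supports and Hecke operators are the local-global compatibility of \cite[Theorem 4.1 and Lemma 4.17]{CEGGPS}; see also \cite[\S5]{Wild} and \cite[\S5]{OBW}.

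\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the $\sigma(\tau)$-isotypic part of $\tld H[\lambda]$. By Morita equivalence, $X$ is a direct sum of copies of $\sigma(\tau)^0_\rho$ exactly when it is stable under the order $\End_\cO(\sigma(\tau)^0_\rho)\subset\End_E(\sigma(\tau))$. This property passes to the intersection of $X$ with any $\rK$-stable subspace. We may therefore shrink $U^\wp$, and assume that it is sufficiently small.

An $R_\infty$-linear map $\phi:M(L_\sigma)\to E$ is also $\tld R^\tau$-linear, through $\rho$. By Theorem \ref{thm:gauge}, $\phi(M(L_\kappa))=\rho(J_\kappa)\,\phi(M(L_\sigma))$. So \eqref{fibre} gives
\[
\Hom_\rK(L_\kappa,X)=\rho(J_\kappa)^{-1}\Hom_\rK(L_\sigma,X)
\]
inside $\Hom_\rK(\sigma(\tau),X[1/p])$. The module $X$ is generated by the images of the maps $\mathrm P_\kappa\to X$, and each such map factors through $L_\kappa$. Hence
\[
X=\sum_\kappa L_\kappa\otimes\Hom_\rK(L_\kappa,X)=\sigma(\tau)^0_\rho\otimes_\cO\Hom_\rK(L_\sigma,X).\qedhere
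\]
\end{proof}

\begin{cor}\label{cor:several}
Let $\mathcal S$ be a set of places above $p$, at each of which $r$ satisfies the hypotheses of Theorem \ref{main}. Let $\tld H_{\mathcal S}$ be the cohomology completed at all places of $\mathcal S$, with any level and weight elsewhere. Then the $\bigotimes_{\wp\in\mathcal S}\sigma(\tau_\wp)$-isotypic part of $\tld H_{\mathcal S}[\lambda]$ is a direct sum of copies of $\bigotimes_{\wp\in\mathcal S}\sigma(\tau_\wp)^0_{\rho_\wp}$.
\end{cor}

\begin{proof}
Fix $\wp\in\mathcal S$. The isotypic part $X$ is fixed by the first congruence subgroups at the other places of $\mathcal S$. So it is the intersection of a stable subspace with the cohomology completed at $\wp$ alone, at this level. By Theorem \ref{main}, $X$ is stable under $\End_\cO(\sigma(\tau_\wp)^0_{\rho_\wp})$. This holds for every $\wp\in\mathcal S$. So $X$ is a module over $\End_\cO\big(\bigotimes_\wp\sigma(\tau_\wp)^0_{\rho_\wp}\big)$, and Morita equivalence gives the result.
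\end{proof}

\end{document}
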